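# An integral Modica estimate and the sharp-interface limit of phase transitions in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that phase fields with bounded Allen–Cahn energy and bounded diffuse Willmore energy satisfy equipartition of energy and converge to an integral varifold with square-integrable mean curvature. This holds in every dimension and for every smooth, even, uniformly elliptic anisotropy. There are three consequences. First, the modified De Giorgi conjecture on the approximation of the Willmore functional, proved by Röger and Schätzle in dimensions two and three, holds in all dimensions. Second, arbitrary bounded-energy critical points of the anisotropic Allen–Cahn energy converge to stationary integral varifolds, as conjectured by De Rosa and Pigati. Third, the anisotropic Allen–Cahn flow converges unconditionally to an integral Brakke flow. The main new tool is an integral form of Modica's gradient bound that holds for functions which need not solve any equation.

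## 1. Introduction

### 1.1 Setting

Let $n\ge2$, let $m=n-1$, and let $\Omega\subset\mathbb R^n$ be open.

The potential $W\in C^2(\mathbb R)$ vanishes at $\pm1$, is positive elsewhere, and satisfies $W''\ge c>0$ on $\{|s|\ge1-\delta_0\}$ for some $\delta_0\in(0,1)$. The model is $W=(1-s^2)^2/4$. Put $\sigma=\int_{-1}^1\sqrt{2W}$.

The anisotropy $H(x,p)$ is $C^2$ on $\Omega\times(\mathbb R^n\setminus\{0\})$. Each $H(x,\cdot)$ is a norm, and
$$a:=D_p^2(H^2/2)=HH_{pp}+H_p\otimes H_p$$
is positive definite for $p\neq0$. The *isotropic* case is $H=|p|$.

For $u\in W^{2,2}_{\rm loc}(\Omega)$ write $h=H(x,\nabla u)$ and $z=H_p(x,\nabla u)$, with $z=0$ where $\nabla u=0$. The energy density, the discrepancy and the first variation are
$$e=\frac\varepsilon2h^2+\frac{W(u)}\varepsilon,\qquad \xi=\frac\varepsilon2h^2-\frac{W(u)}\varepsilon,\qquad v=-\varepsilon\operatorname{div}(hz)+\frac{W'(u)}\varepsilon .$$
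We set $\mu_\varepsilon=e\,dx$. The diffuse Willmore energy is $\int v^2/\varepsilon$.

### 1.2 Previous results

Modica [Mo] proved that $\xi\le0$ for bounded entire solutions of the isotropic equation $v=0$. This bound yields a monotonicity formula. On that basis Hutchinson and Tonegawa [HT] proved convergence of critical points to stationary integral varifolds, and Ilmanen [Il] and Tonegawa [To] proved convergence of the parabolic equation to integral Brakke flows. The method meets two obstructions.

**Rough right-hand sides.** De Giorgi [DG] proposed to approximate the Willmore functional by phase fields. His original functional does not retain the curvature term in the limit [BFP]. The standard modified conjecture says that $\int(e+v^2/\varepsilon)$ Γ-converges, at sets with $C^2$ boundary, to $\sigma$ times area plus Willmore energy.

The upper bound is due to Bellettini and Paolini [BP]. Röger and Schätzle [RS] proved the lower bound, equipartition and integrality for $n=2,3$; see also [NT] for $n=2$. In general dimension, Nguyen and Wang [NW] proved integrality when the diffuse mean curvature is bounded in $L^q$ with $q>n-1$. To my knowledge the conjecture has remained open for all $n\ge4$, where the $L^2$ bound is supercritical.

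**Anisotropy.** Cozzi, Farina and Valdinoci [CFV1] proved Modica's bound for a general class of anisotropic equations. Their monotonicity formula [CFV2] needs an extra condition on $H$, and the classical formula fails for general anisotropies [Al1].

De Rosa and Pigati [DRP] proved convergence to integral varifolds for stable critical points and for those of bounded Morse index. They conjectured that no stability assumption is needed.

For the parabolic equation, convergence to the level-set flow is known [ES]. Laux, Stinson and Ullrich [LSU] proved convergence to distributional solutions under an assumption of energy convergence. Integral anisotropic Brakke flows have recently been obtained by elliptic regularization [ER].

### 1.3 New results

Let $\mathbb P=S^{n-1}/\{\pm1\}$ and define
$$\Pi(x,p)=I-\frac{p\otimes H_p(x,p)}{H(x,p)},\qquad \ell(x,p)=\frac{H_x(x,p)}{H(x,p)}.$$
Both are even and $0$-homogeneous in $p$, so they are functions on $\Omega\times\mathbb P$.

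**Theorem A.** *Let $\varepsilon\to0$ along a sequence, and let $u_\varepsilon\in W^{2,2}_{\rm loc}(\Omega)$ satisfy*
$$\sup_\varepsilon\int_{\Omega'}\Big(e+\frac{v^2}\varepsilon\Big)<\infty\qquad\text{for every }\Omega'\Subset\Omega .$$
*Pass to a subsequence such that $\mu_\varepsilon\rightharpoonup\mu$. Then:*

1. *$\xi\to0$ in $L^1_{\rm loc}(\Omega)$.*
2. *$\mu=\sigma\,\theta\,H(x,\nu)\,\mathcal H^m\llcorner\Sigma$, where $\Sigma$ is countably $m$-rectifiable with unit normal $\nu$, and $\theta$ takes positive integer values.*
3. *There is $\mathbf h\in L^2_{\rm loc}(\mu;\mathbb R^n)$, parallel to $\nu$, such that*
$$\int\big(\Pi(x,\nu):DX+\ell(x,\nu)\cdot X\big)\,d\mu=-\int\mathbf h\cdot X\,d\mu\qquad\text{for all }X\in C^1_c(\Omega;\mathbb R^n),\tag{1.1}$$
$$\int\phi\,H(x,\mathbf h)^2\,d\mu\le\liminf_{\varepsilon\to0}\int\phi\,\frac{v^2}\varepsilon\qquad\text{for all }0\le\phi\in C_c(\Omega).\tag{1.2}$$
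4. *For every $\Psi\in C_c(\Omega\times\mathbb P;\mathbb R^n)$,*
$$\int v\,\nabla u_\varepsilon\cdot\Psi(x,\nabla u_\varepsilon)\,dx\to\int\mathbf h\cdot\Psi(x,\nu)\,d\mu .$$

The left side of (1.1) is the first variation of $\sigma\int_\Sigma\theta H(x,\nu)\,d\mathcal H^m$. Thus $\mathbf h$ is the anisotropic mean curvature of the integral varifold $(\Sigma,\theta)$.

For a $C^2$ hypersurface $\{d=0\}$ with $\nabla d\neq0$, let $\kappa_H=\operatorname{div}\big(H_p(x,\nabla d)\big)$. In the isotropic case this is the sum of the principal curvatures.

**Theorem B (the modified De Giorgi conjecture).** *Let $H=H(p)$. Define $\mathcal F_\varepsilon(u)=\int_\Omega(e+v^2/\varepsilon)$ on $W^{2,2}_{\rm loc}(\Omega)$, and*
$$\mathcal F(E)=\sigma\int_{\partial E\cap\Omega}(1+\kappa_H^2)\,H(\nu)\,d\mathcal H^m .$$

1. *If $E$ is an open set of class $C^2$ in $\Omega$ and $u_\varepsilon\to2\chi_E-1$ in $L^1_{\rm loc}(\Omega)$, then $\liminf\mathcal F_\varepsilon(u_\varepsilon)\ge\mathcal F(E)$.*
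2. *If $E\subset\mathbb R^n$ is a bounded open set of class $C^2$ with $\mathcal H^m(\partial E\cap\partial\Omega)=0$, there are $u_\varepsilon\to2\chi_E-1$ in $L^1$ with $\mathcal F_\varepsilon(u_\varepsilon)\to\mathcal F(E)$.*

In the next two theorems, $M$ is a closed Riemannian $n$-manifold, $H$ is an anisotropy on $T^*M$, and integrals and divergences are Riemannian.

**Theorem C (the De Rosa–Pigati conjecture).**

1. *Let $u_\varepsilon:M\to[-1,1]$ be weak solutions of $v=0$ with bounded energy. Along a subsequence, $\xi\to0$ in $L^1$ and $\mu_\varepsilon\rightharpoonup\sigma\theta H(x,\nu)\mathcal H^m\llcorner\Sigma$, where $(\Sigma,\theta)$ is an $H$-stationary integral varifold.*
2. *Let $H=H(p)$ on $\mathbb R^n$ and $\varepsilon=1$. Every locally bounded entire weak solution of $v=0$, other than $u\equiv\pm1$, satisfies*
$$\liminf_{R\to\infty}R^{1-n}\int_{B_R}e\ \ge\ c(n,H,W)>0 .$$

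**Theorem D (convergence to Brakke flow).** *Let $u_\varepsilon:M\times[0,\infty)\to[-1,1]$ solve $\varepsilon\partial_tu_\varepsilon=-v$ in the usual class $W^{1,2}(0,T;L^2)\cap L^2(0,T;W^{2,2})$ for all $T$. Assume that the initial energies are bounded.*

*Along a subsequence, the energy measures converge to measures $\mu_t$ for every $t\ge0$. For almost every $t$, the measure $\mu_t$ has the form in Theorem A(2) and satisfies (1.1) with a normal field $\mathbf h_t\in L^2(\mu_t)$. With $\mathbf v_t=D_p(H^2/2)(x,\mathbf h_t)$,*
$$\Big[\int\phi\,d\mu_t\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+\mathbf v_t\cdot\nabla\phi-\phi\,H(x,\mathbf h_t)^2\big)\,d\mu_t\,dt$$
*for all $0\le t_1<t_2$ and all nonnegative $\phi\in C^1(M\times[0,\infty))$.*

### 1.4 Method and credit

We replace the pointwise inequality $\xi\le0$ by the statement that **$\xi_+$ is bounded in $W^{1,1}_{\rm loc}$** in terms of the energy and the diffuse Willmore energy (Proposition 2.2). The proof is a divergence-form counterpart of the $P$-function computation in [CFV1], and it uses the sign of the same remainder term.

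Adding $\xi_+I$ to the stress tensor then produces a tensor with controlled divergence, all of whose averages have rank at least $n-1$. A heat-flow argument shows that such a tensor cannot spread over many small pieces. This replaces the monotonicity formula.

That argument adapts the entropy method of De Philippis, Gennaioli, Pigati and Rindler [DGPR]. Their method builds on work of Gennaioli and Rindler and gives the anisotropic Michael–Simon inequality, first proved for all convex hypersurface anisotropies by Firester and Tsiamis [FT]. We need a version at a positive scale and prove it in full.

For integrality we use Allard's constancy argument [Al2] and slicing along normal lines, as in [DRP]. The decay argument in Section 7 is inspired by Schätzle [Sc].

Apart from textbook material, we quote two results.

- **[DR]** If a matrix-valued Radon measure on $\Omega$ has a measure as its divergence, then its polar has rank at most $n-1$ almost everywhere with respect to its singular part.
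- **[DDG]** Consider an $(n-1)$-varifold with locally bounded first variation with respect to a positive $C^1$ integrand that is strictly convex in non-radial directions. If its lower $(n-1)$-density is positive almost everywhere with respect to its weight, then it is rectifiable.

## 2. The integral Modica estimate

We write $(Dy)_{ij}=\partial_jy_i$ and take divergences of matrices by rows. Uniform convexity of $H^2/2$ gives, at each $x$,
$$|H_p(p)\cdot p'|\le1-c\min_\pm|p\pm p'|^2\qquad\text{if }H(p)=H(p')=1.\tag{2.1}$$
The following lemma is the atomic condition of [DDG].

**Lemma 2.1.** *Fix $x$. Let $\pi$ be a nonnegative measure on $\mathbb P$ of mass $|\pi|\le1$, and let $A=\int\Pi(x,\nu)\,d\pi(\nu)+(1-|\pi|)I$. If $Aw=0$ and $w\ne0$, then $\pi$ is the unit Dirac mass at the direction of $w$. In particular, $\operatorname{rank}A\ge m$.*

*Proof.* The equation $Aw=0$ reads $w=\int(H_p(\nu)\cdot w)\,\nu/H(\nu)\,d\pi$. Hence
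$$H(w)\le\int|H_p(\nu)\cdot w|\,d\pi\le|\pi|\,H(w).$$
Equality must hold throughout, and (2.1) gives the claim. ∎

These matrices form a compact convex set, and having rank at least $m$ is an open condition. Since Theorem A is local, we may shrink $\Omega$ and assume the following.

- The bounds on $H,H_p,H_{pp}$ and the ellipticity are uniform in $x$.
- $|H_x|\le\Lambda|p|$ and $|H_{px}|\le\Lambda$ for a constant $\Lambda$.
- One compact convex set $K$ of matrices of rank at least $m$ contains $I$ and every $\Pi(x,\nu)$.

If $H=H(p)$, no shrinking is needed and $\Lambda=0$. Constants $c,C$ depend only on $n$, $W$, $K$ and the bounds in the first item, unless stated otherwise.

In Sections 2, 3 and 5 we fix $\varepsilon>0$ and $u\in W^{2,2}_{\rm loc}$ with $e,v^2\in L^1_{\rm loc}$. Then $hz\in W^{1,2}_{\rm loc}$, so $W'(u)\in L^2_{\rm loc}$ and $e,\xi\in W^{1,1}_{\rm loc}$. For $\eta\in C^1_c(\Omega)$ set
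$$\mathcal M=\int\eta^2e,\qquad \mathcal D=\int\eta^2\frac{v^2}\varepsilon+\int\big(|\nabla\eta|^2+\Lambda^2\eta^2\big)e .$$

For a vector field $y\in W^{1,2}_{\rm loc}$ let $\mathcal N(y)=(Dy)y-(\operatorname{div}y)\,y$. Direct computation and smooth approximation give
$$\operatorname{div}\mathcal N(y)=\operatorname{tr}\big[(Dy)^2\big]-(\operatorname{div}y)^2\tag{2.2}$$
in distributions. If $y$ is bounded, (2.2) can be tested with compactly supported functions in $W^{1,2}\cap L^\infty$.

**Proposition 2.2 (integral Modica estimate).**
$$\int_{\{\xi>0\}}\eta^2\frac{|\nabla\xi|^2}{\varepsilon h^2}\le C\mathcal D,\qquad\text{and hence}\qquad\int\eta^2|\nabla\xi_+|\le C\sqrt{\mathcal M\mathcal D}.$$

*Proof.* **Pointwise identities.** We work almost everywhere on $\{\nabla u\neq0\}$, which contains $\{\xi>0\}$. Let $G=H_{pp}(x,\nabla u)$. Then
$$G\ge0,\qquad G\nabla u=0,\qquad |hG|\le C,\qquad z\cdot\nabla u=h,\qquad a=hG+z\otimes z,$$
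$$\nabla h=D^2u\,z+O(\Lambda h),\qquad Dz=GD^2u+O(\Lambda).$$
Define
$$X:=\frac{\nabla\xi+v\nabla u}{\varepsilon h^2}=\frac{\nabla h}h-\frac{\operatorname{div}(hz)}{h^2}\,\nabla u .$$
The potential has cancelled in the last expression. It gives
$$z\cdot X=-\operatorname{div}z,\qquad hGX=G\nabla h=GD^2u\,z+O(\Lambda)=(Dz)z+O(\Lambda).$$
Therefore
$$\mathcal N(z)=aX+O(\Lambda),\qquad(\operatorname{div}z)^2\le aX\cdot X.\tag{2.3}$$

Let $R=G^{1/2}D^2u\,G^{1/2}$. Then $\operatorname{tr}[(GD^2u)^2]=|R|^2$, which is the remainder term of [CFV1]. The identity
$$GD^2u\,a=hG^{1/2}RG^{1/2}+(GD^2u\,z)\otimes z$$
shows that $|GD^2u|\le C(|R|+|X|+\Lambda)$. Consequently
$$\operatorname{tr}[(Dz)^2]\ge|R|^2-C\Lambda(|R|+|X|+\Lambda)\ge-C\Lambda(|X|+\Lambda).\tag{2.4}$$

**Integration by parts.** We claim that
$$\int_{\{\xi>0\}}\nabla(\eta^2\xi)\cdot\mathcal N(z)=\int_{\{\xi>0\}}\eta^2\xi\,\Big((\operatorname{div}z)^2-\operatorname{tr}[(Dz)^2]\Big).\tag{2.5}$$
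Choose $\chi_k\in C^1_c((\frac1{2k},2k);[0,1])$ equal to $1$ on $[\frac1k,k]$, with $|s\chi_k'(s)|\le C$. Apply (2.2) to the field $hz/\max\{h,\frac1{4k}\}\in W^{1,2}_{\rm loc}\cap L^\infty$. Test with $\eta^2\xi_+\chi_k(h)\in W^{1,2}\cap L^\infty$. The field and its derivative agree with $z$ and $Dz$ almost everywhere on $\{h>\frac1{4k}\}$. We have
$$\xi_+\le\varepsilon h^2,\qquad h|Dz|+|\nabla h|\le C(|D^2u|+\Lambda h),\qquad|\nabla\xi|\le Ch\big(\varepsilon|\nabla h|+|W'(u)|/\varepsilon\big).$$
These bounds allow dominated convergence as $k\to\infty$, which proves (2.5).

**Absorption.** On $\{\xi>0\}$ put $w=\varepsilon h^2$ and $f=v\nabla u/w$. Then
$$\nabla\xi=w(X-f),\qquad w|f|^2\le Cv^2/\varepsilon,\qquad \xi\le\tfrac12w\le e .$$
Here $\xi\le w/2$ because $W\ge0$. Insert (2.3) and (2.4) into (2.5). With all integrals taken over $\{\xi>0\}$, we obtain
$$\int\eta^2w\,aX\cdot X\le\frac12\int\eta^2w\,aX\cdot X+C\int w\,|\eta|\,(|X|+\Lambda)\big(|\eta f|+|\nabla\eta|+\Lambda|\eta|\big).$$
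The left side is finite, since $w|X|^2\le C\varepsilon(|D^2u|^2+\Lambda^2h^2)$. Young's inequality now gives $\int\eta^2w|X|^2\le C\mathcal D$. Since $|\nabla\xi|^2/w=w|X-f|^2$, the first estimate follows. The second follows from it by Cauchy–Schwarz. ∎

The stress tensor
$$T=eI-\varepsilon\nabla u\otimes hz=\varepsilon h^2\,\Pi(x,\nabla u)-\xi I$$
belongs to $W^{1,1}_{\rm loc}$, and differentiation gives
$$\operatorname{div}T=v\nabla u+\varepsilon h^2\,\ell(x,\nabla u).\tag{2.6}$$
Define the corrected tensor and its weight by
$$S=T+\xi_+I=\varepsilon h^2\,\Pi+\xi_-I,\qquad \tilde e=\varepsilon h^2+\xi_-=e+\xi_+ .$$
Both $S$ and $\operatorname{div}S$ vanish almost everywhere on $\{\tilde e=0\}$, and we omit that set from integrals with denominator $\tilde e$. By (2.6) and Proposition 2.2,
$$e\le\tilde e\le2e,\qquad S/\tilde e\in K,\qquad\int\eta^2\frac{|\operatorname{div}S|^2}{\tilde e}\le C\mathcal D.\tag{2.7}$$

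## 3. Two elementary estimates

The first estimate below is standard in the isotropic case; compare [RS].

**Lemma 3.1.** *For $0<\delta<\delta_0$,*
$$\int_{\{|u|\ge1-\delta\}}\eta^2\Big(e+\frac{W'(u)^2}\varepsilon\Big)\le C\delta\mathcal M+C\delta^{-1}\varepsilon^2\mathcal D.\tag{3.1}$$
*Moreover,*
$$\varepsilon^3\int\eta^2|D^2u|^2+\varepsilon\int|\nabla(\eta^2e)|\le C(\mathcal M+\varepsilon^2\mathcal D).\tag{3.2}$$

*Proof.* Let $g$ be the continuous function that equals $W'$ on $\{|s|\ge1-\delta\}$, vanishes at $0$, and is linear on $[-1+\delta,0]$ and on $[0,1-\delta]$.

For $|s|>1-\delta$ we have $g'\ge c$ and $W'g=g^2\ge cW$.

For $|s|<1-\delta$ we have $|g|+|g'|\le C\delta$, $g^2\le CW$, and $W'g\ge-C\delta W$. The last inequality holds because $W'g\ge0$ for $|s|\ge1-\delta_0$, while $W\ge c$ for $|s|\le1-\delta_0$.

Multiply the definition of $v$ by $\eta^2g(u)$ and integrate:
$$\int\eta^2\Big(\varepsilon g'h^2+\frac{W'g}\varepsilon\Big)=\int\big(\eta^2vg-2\varepsilon\eta g\,hz\cdot\nabla\eta\big)\le\frac\delta{2\varepsilon}\int\eta^2g^2+\frac{C\varepsilon^2}\delta\mathcal D .$$
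This yields (3.1). If $u$ is unbounded, first truncate $g$ at $\pm k$, absorb using $W'g_k\ge g_k^2$ on $\{|s|\ge1-\delta\}$, and let $k\to\infty$.

Taking $\delta=\delta_0/2$ gives
$$\int\eta^2W'(u)^2/\varepsilon\le C(\mathcal M+\varepsilon^2\mathcal D).$$

Next test (2.2) for $y=hz$ with $\eta^2$. We have $Dy=aD^2u+O(\Lambda h)$ and $\operatorname{tr}[(aD^2u)^2]\ge c|D^2u|^2$ on $\{\nabla u\ne0\}$, while $Dy$ and $D^2u$ vanish almost everywhere on $\{\nabla u=0\}$. Thus
$$\int\eta^2|D^2u|^2\le C\int\eta^2(\operatorname{div}y)^2+C\int(|\nabla\eta|^2+\Lambda^2\eta^2)h^2 .$$
Since $\varepsilon^3(\operatorname{div}y)^2\le2\varepsilon v^2+2W'(u)^2/\varepsilon$, this bounds the first term in (3.2). The second is bounded using
$$\varepsilon|\nabla e|\le C\big(e+\Lambda^2\varepsilon^2e+\varepsilon^3|D^2u|^2+W'(u)^2/\varepsilon\big).\qquad∎$$

## 4. A heat-flow inequality

**Proposition 4.1.** *Let $K$ be a compact convex set of $n\times n$ matrices of rank at least $m$. Let $\rho_0\ge0$ be integrable with compact support, and let $A_0:\mathbb R^n\to K$ be measurable. Suppose that $\operatorname{div}(\rho_0A_0)=\rho_0b_0$, where*
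$$M_0=\int\rho_0>0,\qquad D_0=\int\rho_0|b_0|^2<\infty .$$
*If a union of $N$ cubes of side $\varepsilon$ has $\rho_0$-mass at least $M_0/4$, then*
$$M_0\le C(n,K)\,(N\varepsilon^m)^{2/m}D_0 .$$

*Proof.* **Step 1: dissipation.** Let $\gamma_t=(2\pi t)^{-n/2}e^{-|x|^2/2t}$, and define
$$\rho=\gamma_t*\rho_0,\qquad\rho A=\gamma_t*(\rho_0A_0),\qquad\rho b=\gamma_t*(\rho_0b_0),\qquad p=\nabla\log\rho .$$
By convexity $A\in K$, and by Jensen's inequality $\int\rho|b|^2\le D_0$. Also
$$Ap+\operatorname{div}A=b,\qquad Dp\ge-I/t .$$
The last inequality holds because $Dp+I/t$ is $t^{-2}$ times a covariance matrix.

Since $\rho$ and $\rho A$ solve the heat equation,
$$(\partial_t-\tfrac12\Delta)(\rho|A|^2)=-\rho|\nabla A|^2 .$$
Compact support of $\rho_0$ gives Gaussian decay of $\rho$ and bounds on the derivatives of $A$, locally uniformly in $t>0$. We may therefore integrate this identity. Using also $Ap=b-\operatorname{div}A$, we find
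$$\int_0^t\!\!\int\rho\big(|\nabla A|^2+|Ap|^2\big)\le C(M_0+tD_0).\tag{4.1}$$

**Step 2: the approximate kernel.** Let $\lambda_1\le\lambda_2$ be the two smallest eigenvalues of $A^TA$. On $K$ we have $\lambda_2\ge3c_0$ for some $c_0>0$. Take a smooth $\chi:\mathbb R\to[0,1]$ with $\chi=1$ on $(-\infty,c_0]$ and $\chi=0$ on $[2c_0,\infty)$. Let $y$ be $\chi(\lambda_1)$ times a unit eigenvector for $\lambda_1$.

Locally, and up to sign, $y$ is a smooth function of $A$. Hence $y\otimes y$, $(Dy)y$ and $\mathcal N(y)$ are globally defined and smooth in $x$. We have $|y|\le1$, $|Dy|\le C|\nabla A|$, and
$$0\le|p|^2-(y\cdot p)^2\le C|Ap|^2,\qquad|p\cdot(Dy)y|\le C|Ap|\,|\nabla A|.\tag{4.2}$$
Indeed, if $\lambda_1\ge c_0$, then $|p|\le C|Ap|$. If $\lambda_1<c_0$, then $|y|=1$ nearby, so $(Dy)y\perp y$. In that case the component of $p$ orthogonal to $y$ has length at most $C|Ap|$.

**Step 3: an almost monotone quantity.** Let $\phi:\mathbb R\to[0,1]$ be smooth, nondecreasing and zero near $-\infty$, with $\phi'+|\phi''|\le\alpha$. Set
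$$J(t)=\int\rho\,\phi\big(\log(\sqrt t\,\rho)\big)\,dx .$$
The integrand has compact support. Evaluating $\phi',\phi''$ at $\log(\sqrt t\rho)$, put
$$w=\rho\phi',\qquad\omega=\rho(\phi'+\phi''),\qquad\psi=\int_0^\rho\phi'\big(\log(\sqrt t\,s)\big)\,ds .$$
These functions have compact support and are bounded in absolute value by $\alpha\rho$. They satisfy $w\ge0$, $\nabla w=\omega p$ and $\nabla\psi=wp$. The heat equation gives
$$2J'(t)=\int\Big(\frac wt-\omega|p|^2\Big).\tag{4.3}$$

Since $\operatorname{div}(y\otimes y)=2(Dy)y-\mathcal N(y)$, integration by parts yields
$$\int\omega\,(y\cdot p)^2=\int\nabla w\cdot(y\otimes y)p=-\int w\,(Dp)y\cdot y-2\int w\,p\cdot(Dy)y-\int\psi\operatorname{div}\mathcal N(y).$$
The first term on the right is at most $\int w/t$. We bound the second by (4.2) and the third by (2.2). Combining with (4.3) and the first part of (4.2), we get
$$J'(t)\ge-C\alpha\int\rho\big(|\nabla A|^2+|Ap|^2\big).$$
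By (4.1), we can fix $\alpha=\alpha(n,K)>0$ so that
$$J(t)\ge J(s)-\tfrac1{32}(M_0+tD_0)\qquad\text{for }0<s\le t.\tag{4.4}$$

**Step 4: comparison of two scales.** Let $L=N\varepsilon^m$. Choose $R=R(n)$ with $\int_{B_R}\gamma_1\ge\frac12$, and let $U$ be the $R\varepsilon$-neighbourhood of the cubes. Then $|U|\le CL\varepsilon$, and at time $\varepsilon^2$ we have $\int_U\rho\ge M_0/8$.

Let $\lambda=c(n)M_0/L$ with $c(n)$ small. At that time,
$$\int_{U\cap\{\varepsilon\rho<\lambda\}}\rho\le C\lambda L\le M_0/16 .$$
Choose $\phi$ as in Step 3, equal to $1$ on $[\log\lambda,\infty)$ and to $0$ on $(-\infty,\log\lambda-C_1]$, where $C_1=C_1(\alpha)$. Then $J(\varepsilon^2)\ge M_0/16$.

On the other hand, $\sqrt t\,\rho\le M_0t^{-m/2}$. Hence $J(t)=0$ for $t=C_2L^{2/m}\ge\varepsilon^2$, if $C_2$ is large enough. Now (4.4) gives $M_0\le tD_0$. ∎

## 5. A Faber–Krahn inequality for phase fields

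Fix a grid of closed cubes of side $\varepsilon$. Let $U$ be the union of those that meet $\operatorname{spt}\eta$.

**Proposition 5.1.** *If $U\subset\Omega$, then*
$$\mathcal M\le C\varepsilon^2\mathcal D+C\mu_\varepsilon(U)^{2/m}\int\frac{|S\nabla\eta|^2+\eta^2|\operatorname{div}S|^2}{\tilde e}.\tag{5.1}$$
*In particular, $\mathcal M\le C\big(\varepsilon^2+\mu_\varepsilon(U)^{2/m}\big)\mathcal D$.*

*Proof.* Let $\tau\in(0,1)$. Call a grid cube $Q\subset U$ *light* if $\mu_\varepsilon(Q)\le\tau\varepsilon^m$, and *heavy* otherwise. Put $Q_\delta=Q\cap\{|u|<1-\delta\}$.

Since $e\ge c_\delta/\varepsilon$ on $Q_\delta$, a light cube satisfies $|Q_\delta|\le C_\delta\tau\varepsilon^n$. The Hölder and Sobolev inequalities then give
$$\int_{Q_\delta}\eta^2e\le|Q_\delta|^{1/n}\,\|\eta^2e\|_{L^{n/m}(Q)}\le C_\delta\tau^{1/n}\int_Q\big(\eta^2e+\varepsilon|\nabla(\eta^2e)|\big).$$
Sum over the light cubes and use Lemma 3.1:
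$$\sum_{Q\text{ light}}\int_Q\eta^2e\le(C\delta+C_\delta\tau^{1/n})\mathcal M+C_\delta\varepsilon^2\mathcal D .$$
Fix $\delta$, and then $\tau$, so that the coefficient of $\mathcal M$ is at most $\frac14$. Either $\mathcal M\le C\varepsilon^2\mathcal D$, and we are done, or the integral of $\eta^2e$ over the heavy cubes is at least $\mathcal M/2$.

In the second case apply Proposition 4.1 with $\rho_0=\eta^2\tilde e$ and $A_0=S/\tilde e$, setting $A_0=I$ where this is undefined. We have $\mathcal M\le M_0\le2\mathcal M$, so the heavy cubes have mass at least $M_0/4$. Their number satisfies $N\varepsilon^m\le\mu_\varepsilon(U)/\tau$. Finally,
$$\operatorname{div}(\eta^2S)=\eta^2\operatorname{div}S+2\eta\, S\nabla\eta .$$
This proves (5.1). The last assertion follows from (2.7). ∎

## 6. Proof of Theorem A

The objects $\Sigma,\theta,\nu,\mathbf h$ in the statement are determined by $\mu$, so we may pass to subsequences freely. In this section constants may also depend on the assumed local bounds.

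### Step 1. The positive part of the discrepancy vanishes

By Proposition 2.2, $\eta^2\xi_+$ is bounded in $W^{1,1}$, hence in $L^{n/m}$. The set $\operatorname{spt}\eta\cap\{|u_\varepsilon|<1-\delta\}$ has measure at most $C_\delta\varepsilon$, so the integral of $\eta^2\xi_+$ over it tends to zero. On its complement use $\xi_+\le e$ and (3.1). Letting $\delta\to0$ shows that $\xi_+\to0$ in $L^1_{\rm loc}$.

### Step 2. Limit measures

Define measures on $\Omega\times\mathbb P$ by $V_\varepsilon(\varphi)=\int\varphi(x,\nabla u_\varepsilon)\,\varepsilon h^2\,dx$. Using (2.7), we may assume that
$$V_\varepsilon\rightharpoonup V,\qquad\xi_-\,dx\rightharpoonup\zeta,\qquad\Big(\frac{v^2}\varepsilon+\frac{|\operatorname{div}S|^2}{\tilde e}\Big)dx\rightharpoonup\beta .$$
By Step 1, $\mu=\|V\|+\zeta$, where $\|V\|$ is the projection of $V$ to $\Omega$. We can therefore disintegrate $V=\mu\otimes\pi_x$ with $|\pi_x|\le1$ and $\zeta=(1-|\pi_x|)\mu$. Then
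$$T\,dx\rightharpoonup A\mu,\qquad A(x)=\int\Pi(x,\nu)\,d\pi_x(\nu)+(1-|\pi_x|)I .$$

For continuous $X$ supported in a fixed compact set, Cauchy–Schwarz gives $|\int v\nabla u_\varepsilon\cdot X|\le C\|X\|_{L^2(\mu_\varepsilon)}$. Thus we may assume that $v\nabla u_\varepsilon\,dx\rightharpoonup\mathbf h\mu$ with $\mathbf h\in L^2_{\rm loc}(\mu)$. By (2.6),
$$\operatorname{div}(A\mu)=\Big(\mathbf h+\int\ell\,d\pi_x\Big)\mu .\tag{6.1}$$

Convexity gives $|S\nabla\eta|^2/\tilde e\le\varepsilon h^2|\Pi\nabla\eta|^2+\xi_-|\nabla\eta|^2$. Passing to the limit in (5.1), we obtain for every $\eta\in C^1_c(\Omega)$
$$\int\eta^2d\mu\le C\mu(\operatorname{spt}\eta)^{2/m}\Big(\int|\Pi\nabla\eta|^2dV+\int|\nabla\eta|^2d\zeta+\int\eta^2d\beta\Big).\tag{6.2}$$

### Step 3. Lower density

By differentiation of measures, $\mu$-almost every $x$ satisfies
$$\liminf_{r\to0}\frac{\mu(B_r(x))}{r^n}>0,\qquad\limsup_{r\to0}\frac{\beta(B_r(x))}{\mu(B_r(x))}<\infty .\tag{6.3}$$
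Fix such a point and set $\Theta(r)=r^{-m}\mu(B_r(x))$. A standard cutoff in (6.2) gives, for all small $r$,
$$\Theta(r/2)\le C\,\Theta(r)^{1+2/m}.$$
If $C\Theta(r)^{2/m}\le\frac14$ for one such $r$, iteration gives $\Theta(2^{-j}r)\le4^{-j}\Theta(r)$. This contradicts the first condition in (6.3). Hence $\liminf_{r\to0}\Theta(r)\ge c>0$ at $\mu$-almost every point. In particular, $\mu$ is singular with respect to Lebesgue measure.

### Step 4. Equipartition and rectifiability

By (6.1) and [DR], the matrix $A(x)$ is singular $\mu$-almost everywhere. Lemma 2.1 then shows that $\pi_x=\delta_{\nu(x)}$ for some direction $\nu(x)$. Hence $\zeta=0$, which with Step 1 proves assertion 1. Also, (6.1) becomes (1.1).

The varifold $H(x,\nu)^{-1}V$ has locally bounded $H$-first variation by (1.1), and positive lower density by Step 3. By [DDG] it is rectifiable. Thus $\mu=\vartheta\,\mathcal H^m\llcorner\Sigma$, where $\Sigma$ is countably $m$-rectifiable with normal $\nu$.

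### Step 5. Curvature

Let $\Psi$ be as in assertion 4. For continuous $X$ supported in a fixed compact set,
$$\limsup_{\varepsilon\to0}\Big|\int v\nabla u_\varepsilon\cdot(\Psi-X)\Big|\le C\Big(\int|\Psi(x,\nu(x))-X(x)|^2d\mu\Big)^{1/2}.$$
Approximating $\Psi(x,\nu(x))$ by such fields in $L^2(\mu)$ proves assertion 4. The choice $\Psi=X-(X\cdot\nu)\nu$ shows that $\mathbf h$ is parallel to $\nu$.

Let $H^*(x,\cdot)$ be the dual norm of $H(x,\cdot)$. Pointwise,
$$2v\nabla u_\varepsilon\cdot X-\varepsilon h^2H^*(x,X)^2\le v^2/\varepsilon .$$
Multiply by $\phi\ge0$, integrate and pass to the limit. Taking the supremum over continuous $X$ gives (1.2).

### Step 6. Integrality

**Blow-up.** At $\mu$-almost every point $x_0$, the measure $\mu$ has an approximate tangent plane with multiplicity $\vartheta_0\in(0,\infty)$, the direction $\nu$ is approximately continuous, and $\beta(B_r(x_0))=O(r^m)$. Fix such a point, rotate so that $\nu(x_0)=e_n$, and put $H_0=H(x_0,e_n)$. We must show that $\vartheta_0\in\sigma H_0\mathbb N$.

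The rescaling $u_\varepsilon(x_0+rx)$ replaces $\varepsilon$ by $\varepsilon/r$ and $H$ by $H(x_0+rx,p)$. It multiplies the energy by $r^{-m}$ and the Willmore energy by $r^{2-m}$. A diagonal argument therefore gives a new sequence, still denoted $u_\varepsilon$, with $\varepsilon\to0$, $\Lambda\to0$ and
$$V_\varepsilon\rightharpoonup\big(\vartheta_0\mathcal H^m\llcorner\{x_n=0\}\big)\otimes\delta_{e_n},\qquad|\xi|+v^2/\varepsilon\to0\ \text{ in }L^1_{\rm loc}(\mathbb R^n).$$
It follows that, in $L^1_{\rm loc}$,
$$T-e\,\Pi(x_0,e_n)\to0,\qquad\operatorname{div}T\to0,\qquad\varepsilon h^2-\varepsilon H_0^2(\partial_nu_\varepsilon)^2\to0.\tag{6.4}$$

**The energy of vertical lines.** Take $\chi\in C^1_c((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$, and set
$$f_\varepsilon(x')=\int\chi(x_n)\,e(x',x_n)\,dx_n .$$
Then $f_\varepsilon\rightharpoonup\vartheta_0$ as measures on $\mathbb R^m$. The first $m$ rows of $\Pi(x_0,e_n)$ are those of the identity. Hence (6.4) gives
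$$\nabla f_\varepsilon=\operatorname{div}G_\varepsilon+g_\varepsilon,\qquad G_\varepsilon,g_\varepsilon\to0\ \text{ in }L^1_{\rm loc}(\mathbb R^m).$$

We claim that $f_\varepsilon\to\vartheta_0$ locally in measure. For $\eta\in C_c^\infty(\mathbb R^m)$ put $F_\varepsilon=\eta(f_\varepsilon-\vartheta_0)$. Then $\nabla F_\varepsilon=\operatorname{div}(\eta G_\varepsilon)+k_\varepsilon$. Here $k_\varepsilon$ is bounded in $L^1$, is supported in a fixed compact set, and tends to zero weakly as a measure.

We may assume these functions are smooth, by mollifying at a scale that changes $F_\varepsilon$ by $o(1)$ in $L^1$. With $\Phi$ the fundamental solution of the Laplacian on $\mathbb R^m$,
$$F_\varepsilon=\operatorname{div}\operatorname{div}\big(\Phi*(\eta G_\varepsilon)\big)+\sum_i\partial_i\Phi*(k_\varepsilon)_i .$$
The first term tends to zero in measure by the weak $(1,1)$ Calderón–Zygmund estimate. The second tends to zero in $L^1_{\rm loc}$ because $\nabla\Phi\in L^1_{\rm loc}$. This proves the claim.

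**A good line.** Fix $\delta\in(0,\delta_0)$. For $x'\in\mathbb R^m$ and $|s|<1/\varepsilon$, put
$$U(s)=u_\varepsilon(x',\varepsilon s),\qquad\hat e=\tfrac12H_0^2U'^2+W(U),\qquad\hat\xi=\tfrac12H_0^2U'^2-W(U).$$
Use the claim, (6.4), Lemma 3.1, Fubini's theorem and Chebyshev's inequality. They allow us to choose $x'=x'_\varepsilon$ in the unit ball so that $U\in W^{2,2}$ and
$$\int\hat e\to\vartheta_0,\qquad\int|\hat\xi|+\int_{\{|s|>1/(2\varepsilon)\}}\hat e\to0,\qquad\int U''^2\le C',\qquad\int_{\{|U|\ge1-\delta\}}\hat e\le C'\delta .$$
The constant $C'$ is independent of $\delta$ and of small $\varepsilon$.

The functions $U'$ are bounded in $W^{1,2}$, so they are uniformly bounded and uniformly Hölder continuous. Since $\int W(U)$ is bounded and $W(s)\to\infty$ as $|s|\to\infty$, the functions $U$ are also uniformly bounded. Thus $\hat e$ and $\hat\xi$ are uniformly equicontinuous. It follows that $\hat\xi\to0$ uniformly, and that $\hat e\to0$ uniformly near the two ends of the interval.

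For small $\varepsilon$, we therefore have $|U|>1-\delta$ near the ends, and $|U'|\ge c_\delta>0$ wherever $|U|\le1-\delta$. So $\{|U|<1-\delta\}$ consists of a finite number $j_\varepsilon$ of intervals, each mapped monotonically onto $(-1+\delta,1-\delta)$. Since
$$\big|\hat e-H_0|U'|\sqrt{2W(U)}\big|\le|\hat\xi|,$$
we conclude that
$$\Big|\vartheta_0-j_\varepsilon H_0\int_{-1+\delta}^{1-\delta}\sqrt{2W}\Big|\le C'\delta+o(1).$$
Letting $\varepsilon\to0$ and then $\delta\to0$ gives $\vartheta_0\in\sigma H_0\mathbb N$. This proves assertion 2 and completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

In this section $H=H(p)$. We first identify $\mathbf h$ on smooth hypersurfaces. The limit varifold may have higher multiplicity and may extend beyond the hypersurface.

**Proposition 7.1.** *Let $\mu$ and $\mathbf h$ be as in Theorem A, and let $\Gamma\subset\Omega$ be a $C^2$ hypersurface. Then $H(\mathbf h)=|\kappa_H|$ at $\mu$-almost every point of $\Gamma$.*

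*Proof.* Apply (6.2) to $\psi_j(g)$, where $\psi_j\in C^1(\mathbb R)$ vanishes near $0$, $|\psi_j'|\le1$, and $\psi_j(s)\to s$. Since $\zeta=0$, we get
$$\int g^2d\mu\le C\mu(\{g\ne0\})^{2/m}\Big(\int|\Pi(\nu)\nabla g|^2d\mu+\int g^2d\beta\Big)\qquad\text{for }g\in C^1_c(\Omega).\tag{7.1}$$

Work locally, with $\Gamma=\{d=0\}$, $d\in C^2$ and $\nabla d\ne0$. Constants may now depend on $d$. Put
$$Z=H_p(\nabla d),\qquad Y=\Pi(\nu)^TZ,\qquad k=\mathbf h\cdot Z+\Pi(\nu):DZ\in L^2_{\rm loc}(\mu).$$
Taking $X=fZ$ in (1.1) gives
$$\int Y\cdot\nabla f\,d\mu=-\int kf\,d\mu\qquad\text{for }f\in C^1_c.\tag{7.2}$$

Let $p=\nu/H(\nu)$, $p'=\nabla d/H(\nabla d)$ and $\omega=\min_\pm|p\pm p'|$. Then
$$Y=H_p(p')-\big(p\cdot H_p(p')\big)H_p(p).$$
Both $Y$ and $\Pi(\nu)p'$ are Lipschitz functions of $(p,p')$ that vanish when $p=\pm p'$. Together with (2.1), this gives
$$|Y|+|\Pi(\nu)\nabla d|\le C\omega,\qquad Y\cdot\nabla d\ge c\,\omega^2.\tag{7.3}$$

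At $\mu$-almost every point of $\Gamma$ the tangent planes of $\Sigma$ and $\Gamma$ agree, so $\omega=0$. Since $(DZ)^T\nabla d=0$, at those points $k=\mathbf h\cdot Z+\kappa_H$. Also $|\mathbf h\cdot Z|=H(\mathbf h)$ there, because $\mathbf h$ is normal. It remains to prove that $k=0$ almost everywhere on $\Gamma$.

For $\mu$-almost every $x_0\in\Gamma$, the point $x_0$ is a Lebesgue point of $k$, and the balls $B_r=B_r(x_0)$ satisfy
$$\mu(B_r)\asymp r^m,\qquad\mu(B_r\setminus\Gamma)=o(r^m),\qquad\beta(B_r)+\int_{B_r}k^2d\mu=O(r^m).$$
Fix such a point. Let $\eta\in C^1_c(B_r;[0,1])$ equal $1$ on $B_{r/2}$, with $|\nabla\eta|\le C/r$. Put $I(r)=\int_{B_r}d^2\,d\mu$.

Take $f=\eta^2d$ in (7.2). By (7.3) and Young's inequality,
$$\int\eta^2\omega^2d\mu\le Cr^{-2}I(r)+O(r^{m+2}).\tag{7.4}$$
Now take $g=\eta d$ in (7.1). This function vanishes on $\Gamma$, so $\mu(\{g\neq0\})^{2/m}=o(r^2)$. Using (7.3), (7.4) and $|d|\le Cr$ on $B_r$, we find
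$$I(r/2)\le o(1)\,\big(I(r)+r^{m+4}\big).$$
Iteration gives $I(r)=O(r^{m+4})$. By (7.4), $\int_{B_r}\omega^2d\mu=O(r^{m+2})$.

Finally, take $f=\eta$ in (7.2). Since $\omega=0$ almost everywhere on $\Gamma$,
$$\Big|\int\eta k\,d\mu\Big|\le\frac Cr\,\mu(B_r\setminus\Gamma)^{1/2}\Big(\int_{B_r}\omega^2d\mu\Big)^{1/2}=o(r^m).$$
Therefore $k(x_0)=0$. ∎

**The lower bound.** We may assume that the lower limit is finite. Pass to a subsequence attaining it, and apply Theorem A.

Let $P(s)=\int_{-1}^s\sqrt{2W}\,\chi_{[-1,1]}$. Then $e\ge H(\nabla P(u_\varepsilon))$ and $P(u_\varepsilon)\to\sigma\chi_E$ in $L^1_{\rm loc}$. Lower semicontinuity of the anisotropic total variation gives the Modica–Mortola bound
$$\mu\ge\sigma H(\nu_E)\,\mathcal H^m\llcorner(\partial E\cap\Omega).$$
By (1.2) and Proposition 7.1,
$$\liminf\mathcal F_\varepsilon(u_\varepsilon)\ge\int_\Omega\big(1+H(\mathbf h)^2\big)d\mu\ge\mathcal F(E).$$

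**The upper bound.** We use the construction of [BP] with the anisotropic distance. Let $\nu$ be the inner normal of $E$. The map $(y,s)\mapsto y+sH_p(\nu(y))$ is a $C^1$ diffeomorphism near $\partial E\times\{0\}$. Let $d$ be the $s$-coordinate of its inverse.

Since $H_{pp}(\nu)\nu=0$, we have $\nabla d=\nu(y)/H(\nu(y))$. Hence $d\in C^2$ and $H(\nabla d)=1$. With $Z=H_p(\nabla d)$, a function $u=g(d)$ satisfies
$$h=|g'(d)|,\qquad\operatorname{div}(hz)=g''(d)+g'(d)\operatorname{div}Z .$$

Let $q'=\sqrt{2W(q)}$ with $q(0)=0$. The functions $q\mp1$, $q'$ and $q''$ decay exponentially at $\pm\infty$. Take a smooth cutoff $\chi$ that equals $1$ near $0$ and has small support. Set
$$u_\varepsilon=\chi(d)\,q(d/\varepsilon)+(1-\chi(d))\operatorname{sign}d$$
near $\partial E$, and $u_\varepsilon=2\chi_E-1$ elsewhere. Near $\partial E$,
$$e+\frac{v^2}\varepsilon=\frac1\varepsilon\,q'(d/\varepsilon)^2\big(1+(\operatorname{div}Z)^2\big)+O\big(\exp(-c/\varepsilon)\big).$$
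On $\partial E$ we have $|\nabla d|^{-1}=H(\nu)$ and $\operatorname{div}Z=\kappa_H$. Also $\int q'^2=\sigma$. The coarea formula and $\mathcal H^m(\partial E\cap\partial\Omega)=0$ give $\mathcal F_\varepsilon(u_\varepsilon)\to\mathcal F(E)$. ∎

## 8. Critical points and flows

Near each point of $M$ there are coordinates in which the volume form is $dx$: replace $x_1$ by $\int_0^{x_1}\sqrt{\det g}$. In such coordinates $e$, $\xi$ and $v$ have exactly the form given in Section 1.1. The measure $H(x,\nu)\mathcal H^m\llcorner\Sigma$ depends only on $\Sigma$, on the function $H$ on $T^*M$, and on the volume form. Thus Theorem A holds on $M$, by a partition of unity.

**Proof of Theorem C.** Locally bounded weak solutions belong to $W^{2,2}_{\rm loc}$ by difference quotients, because $p\mapsto HH_p$ is Lipschitz and uniformly monotone.

For part 1, apply Theorem A with $v=0$. By (1.2), $\mathbf h=0$, so the varifold is stationary. This covers the setting of [DRP]: take $H(x,p)=F(x,p^\sharp)$ for their integrand $F$, and note that the values of $W$ outside $[-1,1]$ play no role.

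For part 2, let $\Theta(R)=R^{-m}\int_{B_R}e$. Apply Proposition 5.1 with $\varepsilon=1$, $\Lambda=0$, and a cutoff between $B_{R/2}$ and $B_{3R/4}$. For $R>4\sqrt n$ it gives
$$\Theta(R/2)\le C\big(R^{-2}+\Theta(R)^{2/m}\big)\,\Theta(R).$$
Hence there are $R_0,c_1>0$, depending only on $n,H,W$, such that
$$R\ge R_0\ \text{ and }\ \Theta(R)\le c_1\quad\Longrightarrow\quad\Theta(R/2)\le\tfrac12\Theta(R).$$
Suppose that $\Theta(R_j)\le c_1$ along a sequence $R_j\to\infty$. Fix $r\ge R_0$ and iterate from $R_j$ until the radius lies in $[r,2r)$. This gives $\int_{B_r}e\le Cr^{m+1}/R_j\to0$. Hence $e\equiv0$, and so $u\equiv1$ or $u\equiv-1$. ∎

**Proof of Theorem D.** Write $\mu^\varepsilon_t$ for the energy measure at time $t$. For $\phi\in C^1$,
$$\Big[\int\phi\,d\mu^\varepsilon_t\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}B_\varepsilon(t)\,dt=\int_{t_1}^{t_2}\!\!\int\partial_t\phi\,d\mu^\varepsilon_t\,dt,\tag{8.1}$$
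where
$$B_\varepsilon(t)=\int\Big(\phi\,\frac{v^2}\varepsilon-v\,hz\cdot\nabla\phi\Big).$$
This follows by differentiating the energy and integrating by parts. Smooth approximation justifies the computation in the stated regularity class.

Taking $\phi=1$ shows that $\sup_t\mu_t^\varepsilon(M)$ and $\int_0^\infty\!\int v^2/\varepsilon$ are bounded uniformly in $\varepsilon$. If $\phi>0$, Young's inequality gives, on bounded time intervals,
$$B_\varepsilon(t)\ge c_\phi\int\frac{v^2}\varepsilon-C_\phi .\tag{8.2}$$

For time-independent $\phi>0$, the function $t\mapsto\int\phi\,d\mu^\varepsilon_t-C_\phi t$ is therefore nonincreasing. Apply Helly's theorem to a countable dense family of such $\phi$. We obtain a subsequence with $\mu_t^\varepsilon\rightharpoonup\mu_t$ for every $t\ge0$.

By Fatou's lemma, $\liminf_\varepsilon\int v^2/\varepsilon<\infty$ for almost every $t$. At those times Theorem A gives the asserted structure of $\mu_t$. The fields $\nu_t$ and $\mathbf h_t$ are obtained from $\mu_t$ by differentiation of measures and (1.1). They are therefore measurable in $(x,t)$ and do not depend on any further subsequence.

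Fix $\phi>0$ and such a time $t$. Choose a subsequence attaining $\liminf B_\varepsilon(t)$, which is finite. By (8.2), Theorem A applies along it. Euler's identity gives $hz=a(x,\nabla u_\varepsilon)\nabla u_\varepsilon$. Since $\mathbf h_t$ is parallel to $\nu_t$, it also gives $a(x,\nu_t)\mathbf h_t=\mathbf v_t$. Use (1.2), and Theorem A(4) with $\Psi=a(x,\nu)\nabla\phi$:
$$\liminf_{\varepsilon\to0}B_\varepsilon(t)\ge\int\big(\phi\,H(x,\mathbf h_t)^2-\mathbf v_t\cdot\nabla\phi\big)\,d\mu_t .$$
The lower bound (8.2) permits Fatou's lemma in (8.1). This proves Brakke's inequality for $\phi>0$. For $\phi\ge0$, apply it to $\phi+\tau$ and let $\tau\downarrow0$. ∎
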